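# Recurrence of critical linear switching diffusions and affine recursions, and a central limit theorem for arbitrary matrix products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for recurrence of regime-switching Ornstein–Uhlenbeck processes with matrix drifts, and of affine recursions $X_n=A_nX_{n-1}+B_n$, in every dimension, when the top Lyapunov exponent is zero. The matrices need not be irreducible; we only exclude composition factors on which they act isometrically. The process is recurrent exactly when an explicit Brownian last passage process takes infinite mean time to exceed level 1. Both behaviours occur, and in the plane the criterion is a linear inequality between covariances. The same process is the limit in a functional central limit theorem for products of i.i.d. invertible matrices, valid with no algebraic hypothesis.

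## 1. Introduction

### 1.1 The problem and known results

Let $\Lambda$ be an irreducible continuous-time Markov chain on $\{1,\dots,N\}$, $N\ge2$, with generator $Q$ and invariant law $\pi$. Consider
$$dX_t=(D_{\Lambda_t}X_t+b_{\Lambda_t})\,dt+\sigma_{\Lambda_t}\,d\mathsf B_t\qquad\text{in }\mathbb R^d,\tag{1}$$
where $\mathsf B$ is an independent Brownian motion, the $D_i$ are arbitrary matrices and the $\sigma_i$ are invertible. Observed when $\Lambda$ enters state 1, this is an affine recursion
$$X_n=A_nX_{n-1}+B_n,\qquad (A_n,B_n)\text{ i.i.d.}\tag{2}$$
Let $\lambda$ be the top Lyapunov exponent of the linear part.

Shao [17] sought recurrence criteria for switching diffusions in terms of their coefficients. For (1) with scalar $D_i$ and $b_i=0$, he proved ergodicity when $\lambda<0$ and transience when $\lambda>0$. Zhu and Yin [20] give sufficient conditions for matrix drifts. If (2) preserves no proper affine subspace, it has a stationary law exactly when $\lambda<0$ (Brandt [9], Bougerol–Picard [8]).

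The difficult case is $\lambda=0$. Recurrence is known in dimension one (Babillot–Bougerol–Élie [3]) and for positive matrices (Brofferio–Peigné–Pham [10]). The most general result I know is due to Aoun, Brofferio and Peigné [1]; see also [2]. It gives recurrence for similarities, strongly irreducible matrices, and classes of rank one and nonnegative matrices. In these cases a single real-valued walk controls the process.

Limit laws for $\log\|A_1\cdots A_n\|$ have a similar restriction. They are known for positive matrices [12], in the strongly irreducible and reductive settings (Le Page [15], Benoist–Quint [7]), and when the top exponent is simple (Barrientos–Malicet [5]). Non-Gaussian examples go back to [12]. I know of no earlier limit theorem covering all matrix groups.

### 1.2 The last passage process of a matrix law

Let $\mu$ be a law on $GL_d(\mathbb R)$. We always assume
$$\ell(g):=\log\max(\|g\|,\|g^{-1}\|)\ \text{ has finite moments of all orders.}\tag{M}$$
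Let $G$ be the group generated by $\operatorname{supp}\mu$. Let $G^\circ$ be its intersection with the identity component of its complex Zariski closure, and let $\iota=[G:G^\circ]<\infty$. Let $\mu^\circ$ be the law of the random product at its first return to $G^\circ$. If $\iota=1$, then $\mu^\circ=\mu$.

Let $\mathcal A$ be the real algebra spanned by $G^\circ$. By the Wedderburn–Malcev theorem,
$$\mathcal A=\mathcal A_1\oplus\dots\oplus\mathcal A_q\oplus J .$$
Here $J$ is the radical, with $J^d=0$, and the $\mathcal A_j$ are simple subalgebras whose units $e_j$ are orthogonal idempotents with sum $I$. The projections $\rho_j:\mathcal A\to\mathcal A_j$ are homomorphisms. Concretely, they represent the inequivalent diagonal blocks in a block triangular form with irreducible blocks. We call $j$ a *type* and write $L_j$ for the corresponding simple module. The ideal $I_j=\mathcal Ae_j\mathcal A=(\mathcal A_j\oplus J)^d$ does not depend on the decomposition.

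A word $(j_1,\dots,j_r)$ with $1\le r\le d$ is *admissible* if
$$I_{j_1}\cdots I_{j_r}\ne0,\qquad\text{that is,}\qquad e_{j_1}\mathcal Ae_{j_2}\cdots\mathcal Ae_{j_r}\neq0 .$$
Single letters are admissible, and deleting letters preserves admissibility. A type $j$ is *isometric* if $G^\circ$ preserves an inner product on $L_j$.

Let $S_n^\circ$ be a product of $n$ independent matrices of law $\mu^\circ$, and put $\lambda_j=\lim n^{-1}\log\|\rho_j(S^\circ_n)\|$. Then $\iota\lambda=\max_j\lambda_j$ [13]. Suppose $\lambda=0$, and call $j$ *critical* if $\lambda_j=0$. Then
$$(\iota n)^{-1/2}\big(\log\|\rho_j(S_n^\circ)\|\big)_{j\text{ critical}}\Rightarrow\mathcal N(0,\Sigma)$$
for some matrix $\Sigma$; this known fact is reproved in Section 4. Let $W=(W^j)$ be a Brownian motion with covariance $\Sigma$. Define
$$M_t=\max_{(j_1,\dots,j_r)}\ \max_{0=t_0\le\dots\le t_r=t}\ \sum_{i=1}^r\big(W^{j_i}_{t_i}-W^{j_i}_{t_{i-1}}\big),\qquad \tau=\inf\{t:M_t>1\},$$
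where the first maximum is over admissible words of critical types.

### 1.3 Results

**Theorem 1.** Consider (2) with $A_1$ invertible, and suppose that $\ell(A_1)$ and $\log^+|B_1|$ have moments of all orders. Assume that no proper affine subspace is almost surely invariant, that $\lambda=0$, and that no type is isometric. Define $\tau$ from the law of $A_1$.

1. If $\mathbb E\tau=\infty$, there is a constant $K$ such that almost surely $\liminf_n|X_n|\le K$ for all starting points.
2. If $\mathbb E\tau<\infty$, then from each starting point $|X_n|\to\infty$ almost surely.

In particular, the answer does not depend on the law of $B_1$.

For (1), let $\mu$ be the law of the fundamental matrix of $\dot x=D_{\Lambda_t}x$ between two successive entrances to state 1. We shall see that $\iota=1$ and that $\mathcal A$ is the unital algebra generated by $D_1,\dots,D_N$. Call (1) *recurrent* if, from every initial state, $(X,\Lambda)$ almost surely visits every nonempty open set at arbitrarily large times. Recurrence is *positive* or *null* according as an invariant probability exists or not. Call (1) *transient* if $|X_t|\to\infty$ almost surely from every initial state.

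**Theorem 2.** The diffusion (1) is positive recurrent if $\lambda<0$ and transient if $\lambda>0$. Suppose that $\lambda=0$ and no type is isometric. The latter holds whenever some $D_i$ has no eigenvalue on the imaginary axis. Then (1) is null recurrent if $\mathbb E\tau=\infty$ and transient if $\mathbb E\tau<\infty$.

**Theorem 3.** Suppose that $\lambda=0$ and no type is isometric.

1. If there is one critical type, then $\mathbb E\tau=\infty$.
2. Suppose the critical types are 1 and 2, and $(2,1)$ is not admissible. If $(1,2)$ is not admissible, then $\mathbb E\tau=\infty\iff\Sigma_{12}\ge0$. If $(1,2)$ is admissible, then $\mathbb E\tau=\infty\iff2\Sigma_{12}\ge\Sigma_{22}$.
3. Suppose $J=0$. Write $\Sigma_{jk}=\langle w_j,w_k\rangle$ with $w_j\in\mathbb R^m$, $m\ge2$. Then $\mathbb E\tau=\infty$ if and only if the domain $\{y\in S^{m-1}:\langle w_j,y\rangle<0\ \forall j\}$ is nonempty and the first Dirichlet eigenvalue of the spherical Laplacian on it is at most $2m$.

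**Corollary 4 (the plane).** Let $d=2$ in (1), with $\lambda=0$ and no isometric type. The diffusion is null recurrent unless, in some basis,
$$D_i=\begin{pmatrix}a_1(i)&c(i)\\0&a_2(i)\end{pmatrix},\qquad a_1\ne a_2,\qquad \pi(a_1)=\pi(a_2)=0 .$$
In that case solve $Q\psi_j=-a_j$ and put $\Gamma_{jk}=\pi(a_j\psi_k+a_k\psi_j)$. If the $D_i$ commute, the diffusion is recurrent exactly when $\Gamma_{12}\ge0$. Otherwise it is recurrent exactly when $2\Gamma_{12}\ge\Gamma_{22}$.

For example, take two regimes switching at equal rates, with
$$D_\pm=\begin{pmatrix}\pm1&1\\0&\pm\kappa\end{pmatrix},\qquad\kappa\ne0 .$$
Both Lyapunov exponents vanish for every $\kappa$. The diffusion is recurrent if and only if $0<\kappa\le2$.

The last theorem allows isometric types.

**Theorem 5.** Let $g_1,g_2,\dots$ be i.i.d. with any law on $GL_d(\mathbb R)$ satisfying (M), with top exponent $\lambda$. Define $M$ from the law of $e^{-\lambda}g_1$. Then, in law for locally uniform convergence,
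$$\Big(\frac{\log\|g_1\cdots g_{\lfloor nt\rfloor}\|-\lambda nt}{\sqrt n}\Big)_{t\ge0}\Rightarrow(M_t)_{t\ge0}.$$

For instance, suppose $\mathcal A$ consists of all upper triangular matrices, and the logarithms of the moduli of the diagonal entries are uncorrelated, with equal means and unit variances. Then $M_1$ is distributed as the largest eigenvalue of a $d\times d$ GUE matrix [6].

**Scope.** I do not classify critical recurrence when there is an isometric type. That case contains ordinary random walks, for which no criterion involving only the linear part can hold. My moment assumption on $B_1$ is stronger than that of [1].

**Method and credits.** The main step is Proposition 8, which rules out substantial cancellation in reducible products. Lemma 6 adapts Furstenberg's minimal-dimension argument. Removing a moving boundary by a change of measure goes back to Novikov, and strong approximation is used for exit problems in [11]. Exit times from cones appear in Varopoulos's work on amenable Lie groups. Theorem 3(2) parallels the criteria for reflected Brownian motion in a wedge [18] and for planar queueing processes [16].

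## 2. Conventions and a reduction

Events indexed by $n$ hold *with overwhelming probability* (w.o.p.) if they fail with probability $O(n^{-p})$ for every $p$, uniformly in the stated parameters. Polynomially many such events can be intersected. The number $\varepsilon>0$ is arbitrarily small, and constants may depend on $\varepsilon$ and $p$. By (M), $\max_{i\le n}\ell(g_i)\le n^\varepsilon$ w.o.p. Modules are finite-dimensional and normed. *Dyadic* means belonging to $\{1,2,4,\dots\}$.

Call $\mu$ *prepared* if $\iota=1$ and $\mu(\{I\})>0$. Then every finite-index subgroup of $G$ is Zariski dense in $G$. Hence, in any $\mathcal A$-module, a subspace with finite $G$-orbit is invariant.

For any $\mu$, the law $\mu^*=\frac12(\delta_I+\mu^\circ)$ is prepared. Indeed, the semigroup generated by $\operatorname{supp}\mu$ is Zariski dense in $G$, and its elements in $G^\circ$ are products of first-return words. So $\operatorname{supp}\mu^\circ$ generates a Zariski dense subgroup of $G^\circ$. In particular $\mu^*$ has the same algebra, types and admissible words as $\mu$.

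The return time to $G^\circ$ has mean $\iota$ and an exponential tail, so $\mu^*$ satisfies (M). Left and right products give the same $\mu^\circ$, since a word in $G^\circ$ has a proper prefix in $G^\circ$ exactly when it has a proper suffix in $G^\circ$.

In Sections 3 and 4, $\mu$ is prepared unless stated otherwise.

## 3. Absence of cancellation

Write $h_{s,t}=g_t\cdots g_{s+1}$ and $h_t=h_{0,t}$.

**Lemma 6.** As $m\to\infty$, $\sup_H\mathbb P(h_m\in H)\to0$, where $H$ ranges over the proper linear subspaces of $\mathcal A$.

*Proof.* Put $\phi_m(H)=\mathbb P(h_m\in H)$ and $a_{k,m}=\sup_{\dim H=k}\phi_m(H)$. Since $\phi_{m+l}(H)=\mathbb E\,\phi_m(h_l^{-1}H)$, the sequence $a_{k,m}$ decreases to a limit $a_k$. Clearly $a_0=0$.

Suppose $k<\dim\mathcal A$ is least with $a:=a_k>0$, and fix an integer $K>2/a$. Distinct $k$-dimensional subspaces meet in smaller dimension. By inclusion–exclusion, for large $m$ fewer than $K$ of them satisfy $\phi_m(H)\ge a/2$.

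A $k$-dimensional subspace $H\ni I$ has infinite orbit under left multiplication by $G$, since otherwise it would be invariant and contain $G$. Its orbit under the semigroup generated by $(\operatorname{supp}\mu)^{-1}$ is then infinite too. The supports of $\mu^{*l}$ increase with $l$. So for some $l$ there are $K$ elements $g\in\operatorname{supp}\mu^{*l}$ with distinct $g^{-1}H$.

This distinctness persists under small changes of the $g$'s and of $H$. By compactness, and since $\mu^{*(l+1)}\ge\mu(\{I\})\mu^{*l}$, there are $l$ and $\delta>0$ such that
$$\mathbb P(h_l^{-1}H\notin\mathcal H)\ge\delta$$
for every such $H$ and every family $\mathcal H$ of fewer than $K$ subspaces. By right translation this holds whenever $H$ contains an invertible element. For all other $H$ we have $\phi_{m+l}(H)=0$.

Thus $a_{k,m+l}\le(1-\delta)a_{k,m}+\delta a/2$ for large $m$. Letting $m\to\infty$ gives a contradiction. ∎

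**Lemma 7.** For each module $U$ and each $\eta>0$ there is $C$ such that, for all $n\ge0$ and $x\in U$,
$$\mathbb P\Big(\sup_{a\in\mathcal A,\ \|a\|\le1}|h_nax|>C|h_nx|\Big)\le\eta .$$

*Proof.* Choose $m$ so that the supremum in Lemma 6 is less than $\eta/2$. By compactness there is $\delta>0$ with $\mathbb P(|\varphi(h_m)|<\delta)\le\eta/2$ for all linear forms $\varphi$ of norm one on $\mathcal A$. By Hahn–Banach, each seminorm $p$ on $\mathcal A$ satisfies $p(h_m)\ge\delta\sup_{\|a\|\le1}p(a)$ with probability at least $1-\eta/2$.

For $n\ge m$, condition on $h_{m,n}$ and take $p(a)=|h_{m,n}ax|$. On the above event, $\sup_{\|a\|\le1}|h_nax|\le\delta^{-1}\|h_m\|\,|h_nx|$. The law of $\|h_m\|$ is fixed, which gives the claim. For $n<m$, use $h_nax=(h_nah_n^{-1})h_nx$. ∎

Fix a type $j$ and write $[h]=\|\rho_j(h)\|$. For $x\ne0$ in a module, put
$$\xi_n(x)=\log^+\frac{[h_n]\,|x|}{|h_nx|}.$$

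**Proposition 8.** Suppose $I_j$ annihilates no nonzero vector of the module $U$. Then $\sup_{x\ne0}\|\xi_n(x)\|_{L^p}=O(n^\varepsilon)$ for all $p<\infty$ and $\varepsilon>0$.

*Proof.* **Step 1: a weak estimate suffices.** Suppose that
$$\sup_x\mathbb P(\xi_n(x)>n^\varepsilon)\to0\quad\text{for every }\varepsilon>0.\tag{3}$$
By submultiplicativity, $\xi_{n+m}(x)\le\xi_n(x)+\xi'_m(h_nx)$, where $\xi'$ is built from $g_{n+1},g_{n+2},\dots$. So $a_p(n)=\sup_x\|\xi_n(x)\|_{L^p}$ is subadditive. It is finite by (M).

Let $p\ge2$ be an integer. Expanding the $p$-th power and conditioning at time $n$ gives
$$a_p(2n)^p\le2a_p(n)^p+2^pa_{p-1}(n)^p .$$
By Hölder's inequality and (3), $a_{p-1}(n)\le n^\varepsilon+o(1)a_p(n)$. Hence
$$a_p(2n)\le(2^{1/p}+o(1))\,a_p(n)+2n^\varepsilon .$$
For $p>1/\varepsilon$ this gives $a_p(n)=O(n^\varepsilon)$ along dyadic $n$. Subadditivity and binary expansion extend the bound to all $n$. Monotonicity extends it to all $p$.

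**Step 2: $U=L_j$.** For each unit vector $x$, the map $a\mapsto ax$ is onto $L_j$. By compactness, $\sup_{\|a\|\le1}|hax|\ge c[h]\,|x|$ for all $h$ and $x$. Lemma 7 now gives (3), so the proposition holds for $L_j$.

We record two consequences. First, for $t\le m$ and nonzero $x\in L_j$,
$$0\le\log[h_{t,m}]+\log[h_t]-\log[h_m]\le\xi_t(x)+\xi'_{m-t}(h_tx)+C,\tag{4}$$
and the right side is $O(m^\varepsilon)$ in every $L^p$. Second, for any module $U$, the $\mathcal A_j$-module $e_jU$ is a direct sum of copies of $L_j$. So, uniformly in $y\in e_jU$ and $m\le n$,
$$|\rho_j(h_m)y|\ge e^{-n^\varepsilon}[h_m]\,|y|\quad\text{w.o.p.}\tag{5}$$

**Step 3: general $U$.** We prove the following by downward induction on $k$.

$(\mathrm C_k)$ For every $\varepsilon>0$, the probability that $|h_mx|\ge e^{-n^\varepsilon}[h_m]\,|e_jx|$ tends to 1 as $n\to\infty$, uniformly in $x\in J^kU$ and $0\le m\le n$.

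This is trivial for $k=d$. Assume $(\mathrm C_{k+1})$, and take $x\in J^kU$ with $|e_jx|=1$. Let $\nu(g)$ be the component of $g$ in $J$. Then $e_jg=\rho_j(g)e_j+e_j\nu(g)$, and iteration gives
$$e_jh_mx=\rho_j(h_m)e_jx+\sum_{t=1}^m\rho_j(h_{t,m})z_t,\qquad z_t=e_j\nu(g_t)h_{t-1}x\in e_jJ^{k+1}U .$$
Note that $z_t=c_th_tx$, where $c_t=e_j\nu(g_t)g_t^{-1}\in\mathcal A$.

Put $\Delta=e^{n^\varepsilon}$. By (4), (5) and (M), w.o.p. we have for all $t\le m$
$$|\rho_j(h_m)e_jx|\ge\Delta^{-1}[h_m],\qquad[h_{t,m}][h_t]\le\Delta[h_m],\qquad\|c_t\|\le\Delta .$$
Let $\theta$ be the first $t$ with $|z_t|\ge\Delta^{-3}[h_t]$. It is a stopping time. If $\theta>m$, the three bounds give
$$|e_jh_mx|\ge(\Delta^{-1}-Cn\Delta^{-2})[h_m].$$

If $\theta\le m$, condition at time $\theta$. Apply Lemma 7 to $h_\theta x$ and $(\mathrm C_{k+1})$ to $z_\theta$. With conditional probability tending uniformly to 1,
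$$\Delta\|c_\theta\|\,|h_mx|\ \ge\ |h_{\theta,m}z_\theta|\ \ge\ \Delta^{-1}[h_{\theta,m}]\,|z_\theta|\ \ge\ \Delta^{-4}[h_m].$$
So, outside an event of uniformly vanishing probability, $|h_mx|\ge\Delta^{-6}[h_m]$ in both cases. Since $\varepsilon$ is arbitrary, $(\mathrm C_k)$ follows.

Finally, the hypothesis says that $x\mapsto\sup_{\|a\|\le1}|e_jax|$ is a norm on $U$. Given $x$, choose $a$ with $\|a\|\le1$ and $|e_jax|\ge c|x|$. Applying $(\mathrm C_0)$ to $ax$ and Lemma 7 to $x$ proves (3). ∎

## 4. Matrix products as last passage percolation

We now use right products $S_{s,t}=g_{s+1}\cdots g_t$, and put $F_j(s,t)=\log\|\rho_j(S_{s,t})\|$. By (4), for $r\le s\le t$ with $r<t$,
$$\|F_j(r,t)-F_j(r,s)-F_j(s,t)\|_{L^p}\le C(t-r)^\varepsilon .\tag{6}$$
It follows that
$$|\mathbb EF_j(0,n)-n\lambda_j|\le Cn^\varepsilon,\qquad\|F_j(0,n)-n\lambda_j\|_{L^p}\le Cn^{1/2+\varepsilon}.\tag{7}$$

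For the first bound, telescope $2^{-k}\mathbb EF_j(0,2^kn)$. For the second, let $v(n)$ be the $L^p$ norm of the centred variable, with $p\ge2$. The Marcinkiewicz–Zygmund inequality and (6) give $v(kn)\le C_p\sqrt k\,v(n)+C_{p,k}n^\varepsilon$. Fix $k\geq2$ with $C_p\le k^\varepsilon$ and iterate. For general $n$, expand in base $k$ and use (6).

For an admissible word $\mathbf j=(j_1,\dots,j_r)$, let
$$N_{\mathbf j}=\{x\in\mathbb R^d:I_{j_1}\cdots I_{j_r}x=0\}.$$
This is a proper invariant subspace. When $\lambda=0$, let $\mathcal L(t)$ be the maximum of $\sum_iF_{j_i}(t_{i-1},t_i)$ over admissible words of critical types and integers $0=t_0\le\dots\le t_r=t$.

**Proposition 9.** (a) Uniformly in $x$, w.o.p., for all admissible $\mathbf j$ and all integers $0=t_0\le\dots\le t_r\le m\le n$,
$$|S_{0,m}x|\ge\exp\Big(\sum_iF_{j_i}(t_{i-1},t_i)-n^\varepsilon\Big)\operatorname{dist}(S_{t_r,m}x,N_{\mathbf j}).$$
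(b) If $\lambda=0$, then w.o.p. $\max_{t\le n}\big|\log\|S_{0,t}\|-\mathcal L(t)\big|\le n^\varepsilon$.

*Proof.* (a) Put $N_0=0$ and $N_i=N_{(j_1,\dots,j_i)}$, so that $N_{i-1}\subset N_i$. Since $I_{j_i}^2=I_{j_i}$, the ideal $I_{j_i}$ annihilates no nonzero vector of $\mathbb R^d/N_i$. The vector $x_i=S_{t_i,m}x$ is independent of $S_{t_{i-1},t_i}$. Proposition 8 and Markov's inequality give, w.o.p.,
$$\operatorname{dist}(x_{i-1},N_{i-1})\ge\operatorname{dist}(x_{i-1},N_i)\ge e^{F_{j_i}(t_{i-1},t_i)-n^\varepsilon/d}\operatorname{dist}(x_i,N_i).$$
Chain these inequalities and take a union bound over words and times.

(b) For the lower bound, use (a) with $m=t_r$ and a unit vector $x\perp N_{\mathbf j}$.

For the upper bound, expand each factor as $g=\sum_j\rho_j(g)+\nu(g)$. Since $J^d=0$, the matrix $S_{0,t}$ is a sum of $O(n^d)$ terms
$$\rho_{j_1}(S_{0,t_1-1})\,\nu(g_{t_1})\,\rho_{j_2}(S_{t_1,t_2-1})\cdots\nu(g_{t_{r-1}})\,\rho_{j_r}(S_{t_{r-1},t}),\qquad r\le d .$$
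Such a term vanishes unless its word is admissible. With $t_0=0$ and $t_r=t$, the logarithm of its norm is at most
$$\sum_iF_{j_i}(t_{i-1},t_i)+C\big(1+\max_{i\le n}\ell(g_i)\big).$$

It remains to remove noncritical letters. If $\lambda_j<0=\lambda_k$, then by (7), w.o.p., for all $s\le t\le n$,
$$F_j(s,t)-F_k(s,t)\le\lambda_j(t-s)+n^\varepsilon(1+t-s)^{1/2}\le Cn^{2\varepsilon}.$$
So we may delete the noncritical letters and give their time intervals to neighbouring critical letters. If the word has no critical letter, use any one-letter critical word. By (6), the total cost is $O(n^{2\varepsilon})$ w.o.p. ∎

From now on $\lambda=0$, and $F=(F_j)_{j\text{ critical}}$.

**Proposition 10.** The sequence $(g_i)$ can be coupled with $W$ so that:

(a) for each dyadic $s$, the σ-fields $\mathcal G_s=\sigma(g_i,W_t:i,t\le s)$ and $\mathcal G^s=\sigma(g_i,W_t-W_s:i,t>s)$ are independent;

(b) w.o.p., $\max_{t\le n}|F(0,t)-W_t|\le n^{0.46}$.

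*Proof.* We use Zaitsev's theorem [19], in the coupling form given by Strassen's theorem. Let $x,y>0$. A sum of independent centred random vectors of norm at most $y$ can be coupled with a centred Gaussian vector of the same covariance so that they differ by more than $x$ with probability at most $Ce^{-cx/y}$. The constants depend only on the dimension.

For a unit vector $e$, let $s_n$ be the standard deviation of $\langle e,F(0,n)\rangle$. By (6), $|s_{2n}-\sqrt2s_n|\le Cn^\varepsilon$. Telescoping gives a matrix $\Sigma$ such that, for dyadic $b$,
$$\operatorname{Cov}F(0,b)=b\Sigma+O(b^{1/2+\varepsilon}).$$
Part (b) will identify it with the matrix of Section 1.2.

Consider first an interval of dyadic length $n$. Choose dyadic $b\asymp n^{0.6}$ and $b'\asymp n^{0.9}$. The vectors $Y_i=F((i-1)b,ib)-\mathbb EF(0,b)$ are i.i.d. By (7), truncating them at norm $n^{0.31}$ has no effect w.o.p., and changes their means and covariances by $O(n^{-p})$ for all $p$.

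By Zaitsev's theorem, each sum of $b'/b$ consecutive $Y_i$ can be coupled, within $n^{0.32}$ w.o.p., with a centred Gaussian vector of covariance $b'\Sigma+O(n^{0.6+\varepsilon})$. Positive semidefinite matrices satisfy $\|P^{1/2}-P'^{1/2}\|\le\|P-P'\|^{1/2}$. So we may change this covariance to $b'\Sigma$ at a further cost of $n^{0.32}$ w.o.p.

Do this independently on the $n/b'$ subintervals of length $b'$, and fill in Brownian bridges. W.o.p. the errors are:

- $O(n^{0.42})$ from the couplings;
- $O(n^{0.4+\varepsilon})$ from the means and from (6);
- $O(n^{0.45+\varepsilon})$ from oscillations inside a subinterval, by (7).

Their sum is $O(n^{0.455})$.

Now apply this construction independently on the intervals $[2^k,2^{k+1}]$, with any coupling on $[0,1]$. This gives (a). Up to time $n$, the intervals shorter than $n^{0.1}$ contribute $O(n^{0.2})$ w.o.p., by (M) and Gaussian tails. Each of the $O(\log n)$ others contributes $O(n^{0.455})$ w.o.p. With (6), this gives (b). ∎

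By (6), Proposition 10 and the Brownian modulus of continuity, w.o.p.
$$\sup_{t\le n}|\mathcal L(\lfloor t\rfloor)-M_t|\le Cn^{0.46}.\tag{8}$$
Proposition 9(b) then gives, w.o.p.,
$$\sup_{t\le n}\big|\log\|S_{0,\lfloor t\rfloor}\|-M_t\big|\le n^{0.47}.\tag{9}$$

**Proof of Theorem 5.** Normalise so that $\lambda=0$. For prepared laws, the theorem follows from (9) and Brownian scaling.

In general, observe the product at its returns to $G^\circ$ and insert independent geometric numbers of identity steps. This produces a walk $S^*$ with step law $\mu^*$. We have $S_{0,n}=S^*_{0,k(n)}R_n$, where almost surely $k(n)/n\to2/\iota$ and $\max_{m\le n}\ell(R_m)=o(\sqrt n)$.

The limits for $S^*$ are continuous, so this asymptotically linear time change passes to the limit. It multiplies the covariance by $2/\iota$. This proves the theorem. The same argument proves the convergence defining $\Sigma$ in Section 1.2, and shows that $\mu^*$ has covariance $\iota\Sigma/2$. ∎

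## 5. Brownian estimates

Assume now that no type is isometric. Then $\Sigma_{jj}>0$ for every critical $j$. To see this, note that $G^\circ$ acts strongly irreducibly on $L_j$. If its image in $PGL(L_j)$ is unbounded, the limiting variance is positive by [7, Theorem 1.1]. Otherwise
$$\log\|\rho_j(g)\|=\frac{\log|\det g|_{L_j}|}{\dim L_j}+O(1)\quad\text{on }G^\circ.$$
Zero mean and zero variance would then make $\rho_j(G^\circ)$ bounded, so $j$ would be isometric.

Write $W^j=\langle w_j,\beta\rangle$, where $\beta$ is a standard Brownian motion of dimension $\operatorname{rank}\Sigma$. Put
$$u(T)=\mathbb P(\tau\ge T)=\mathbb P\Big(\sup_{t\le T}M_t\le1\Big).$$
Then $\mathbb E\tau=\infty$ exactly when $\sum_nu(n)=\infty$. There are two cases.

**Case I: $0$ is in the convex hull of the $w_j$.** Since $W^j\le M$ for all $j$, some $j$ satisfies $|W^j_t|\le CM_t$ for all $t$. Hence
$$\mathbb P\Big(\sup_{t\le T}M_t\le R\Big)\le Ce^{-cT/R^2},\tag{10}$$
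and $\mathbb E\tau<\infty$.

**Case II: there is $v$ with $\langle w_j,v\rangle\ge1$ for all $j$.** We assume this for the rest of the section.

Let $M_{s,t}$ be the last passage value over $[s,t]$. Splitting a path at time $s$, or extending its first letter back to time 0, gives
$$M_{s,t}-C|\beta_s|\le M_t\le M_s+M_{s,t}.\tag{11}$$
Put $f(t)=(1+t)^{0.48}-1$, which is increasing and subadditive. Viewing $M$ as a functional of $\beta$, we have
$$M_t(\beta+fv)\ge M_t(\beta)+f(t).\tag{12}$$
Since $f'\in L^2(0,\infty)$, the law of $\beta-fv$ has Cameron–Martin density
$$Z=\exp\Big(-\int_0^\infty f'\,\langle v,d\beta\rangle-\tfrac12|v|^2\int_0^\infty f'^2\,dt\Big),\qquad\mathbb EZ^2<\infty .$$
Let $\Xi=\sup_t|\beta_t|(1+t)^{-0.51}$. Since $|f''(t)|(1+t)^{0.51}$ is integrable, integration by parts gives
$$Z\le e^{C\Xi}.\tag{13}$$

**Lemma 11.** There are $C,\alpha>0$ such that the following hold for all $R,s\ge1$ and $T>0$.

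(a) $u(T/R^2)\le CR^\alpha u(T)$. In particular $u(T)\ge cT^{-\alpha/2}$ for $T\ge1$.

(b) If an event $E$ satisfies $\mathbb P(E\mid\beta_{s+\cdot}-\beta_s)\le\delta\le1$, then
$$\mathbb P\big(E,\ M_t\le R+f(t)\ \forall t\le T\big)\le C(Rs)^\alpha\delta^{1/2}u(T).$$

*Proof.* (a) With probability $c_0>0$, we have $\sup_{t\le1}M_t\le1$ and $M_1\le-1$. Indeed, this holds when $\beta$ stays close to the path $-2tv$ on $[0,1]$. By (11) and scaling, $u(T)\ge u(T+1)\ge c_0u(T/4)$. Iterate.

(b) For $\phi\in\{0,f\}$, consider the statement
$$\mathbb P\big(M_t\le R+\phi(t)\ \forall t\le T\big)\le CR^\alpha u(T)\quad\text{for all }R\ge1,\ T>0.\tag{14}$$
We first show that (14) implies (b) with $\phi$ in place of $f$. For $T\le2s$ this follows from (a).

For $T>2s$, split according to the events $E_i=E\cap\{i-1\le|\beta_s|/\sqrt s<i\}$, $i\ge1$. Given the increments after $s$, the event $E_i$ has probability at most $\min(\delta,Ce^{-ci^2})\le C\delta^{1/2}e^{-ci^2/2}$. On $E_i$, the boundary constraint and (11) force
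$$M_{s,s+t}\le CiRs+\phi(t)\quad\text{for all }t\le T/2 .$$
This event depends only on the increments after $s$. By (14) and (a), it has probability at most $C(iRs)^\alpha u(T)$. Summing over $i$ proves the implication.

For $\phi=0$, statement (14) is (a), so (b) holds with the constant boundary. Apply it to the events $\{\sup_{t\le s}|\beta_t|>y(s/2)^{0.51}\}$ for dyadic $s$. They have probability at most $C\exp(-cy^2s^{0.02})$, and they cover $\{\Xi>y\}$. So for $y\ge1$,
$$\mathbb P\Big(\Xi>y,\ \sup_{t\le T}M_t\le R\Big)\le CR^\alpha e^{-cy^2}u(T).$$
By (12) and (13), it follows that
$$\mathbb P\big(M_t\le R+f(t)\ \forall t\le T\big)\le\mathbb E\Big[Z;\ \sup_{t\le T}M_t\le R\Big]\le CR^\alpha u(T).$$
This is (14) for $\phi=f$, and (b) follows. ∎

## 6. Proof of Theorem 1

Let $g_n=\begin{pmatrix}A_n&B_n\\0&1\end{pmatrix}$ act on $\tilde x=(x,1)$. Its law satisfies (M). Let $\tilde G$ be the group generated by its support.

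### 6.1 Reduction to prepared laws

The Zariski closure of $\tilde G$ is an extension of that of $G$ by a vector group, so their connected components correspond. Observe the recursion at the returns to $\tilde G^\circ$, and insert identity steps as in Section 2. This multiplies $\Sigma$ by a positive constant, which does not affect whether $\mathbb E\tau$ is finite.

The new recursion preserves no proper affine subspace. Two disjoint $\tilde G^\circ$-invariant affine subspaces would give distinct fixed points in the quotient by the sum of their directions. Their difference would be a nonzero fixed vector, giving an isometric type. So there is a unique minimal $\tilde G^\circ$-invariant affine subspace. By normality it is $\tilde G$-invariant, and hence equals $\mathbb R^d$.

Recurrence of the new chain implies recurrence of the original one. For transience, suppose the original chain is in a given ball. With conditional probability at least $1/2$, it is in a fixed larger ball at the next observation time. By Lévy's zero–one law, infinitely many visits to the first ball force infinitely many observed visits to the second. So transience also transfers.

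We may therefore assume that the law of $g_1$ is prepared. We use Proposition 10 for this law, ignoring the trivial type of the last coordinate. Then (8) and (9) hold for the linear parts.

### 6.2 A lower bound on the position

The algebra spanned by $\tilde G$ maps onto $\mathcal A$, carrying a Wedderburn–Malcev decomposition to one of $\mathcal A$. So each type of $\mathcal A$ is a type of the larger algebra, with the same $F_j$ up to $O(1)$. Admissible words remain admissible.

For such a word, $N_{\mathbf j}$ is a proper invariant subspace of $\mathbb R^{d+1}$. It lies in $\mathbb R^d\times\{0\}$, since otherwise it would meet $\mathbb R^d\times\{1\}$ in a proper invariant affine subspace. Hence
$$\operatorname{dist}(\tilde y,N_{\mathbf j})\ge1\quad\text{for all }y\in\mathbb R^d.\tag{15}$$
Proposition 9(a) and (8) now give, uniformly in $y$, w.o.p. as $s\to\infty$,
$$\log|S_{0,s}\tilde y|\ge\sup_{t\le s}M_t-s^{0.47}.\tag{16}$$

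### 6.3 Transience

Let $X_0=x$. The vector $(X_n,1)$ has the law of $S_{0,n}\tilde x$. In Case I, (10) and (16) show that $\mathbb P(|X_n|\le K)=O(n^{-p})$ for every $p$ and $K$. In Case II we claim that
$$\mathbb P(|X_n|\le K)\le C_K\,u(n).\tag{17}$$

Let $E_1$ be the whole space. For dyadic $s$ with $2\le s\le n$, put
$$E_s=\Big\{\log|S_{0,n}\tilde x|<\sup_{t\le s}M_t-s^{0.47}\Big\}.$$
Apply (16) with $\tilde y=S_{s,n}\tilde x$. By Proposition 10(a), $\mathbb P(E_s\mid\mathcal G^s)\le\delta(s)$, where $\delta(s)\le1$ does not depend on $n$ and decays faster than every power.

Let $s$ be the largest dyadic integer, at most $n$, for which $E_s$ occurs. The probability that $s>n/2$ is $O(u(n))$, by Lemma 11(a). Otherwise, on $\{|S_{0,n}\tilde x|\le K+1\}$, every dyadic $s'\in(s,n]$ satisfies
$$\sup_{t\le s'}M_t\le\log(K+1)+s'^{\,0.47}.$$
This implies $M_t\le C_Ks+f(t)$ for all $t\le n/2$. By Lemma 11, these possibilities have total probability at most
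$$C_K\sum_{s\text{ dyadic}}s^{2\alpha}\delta(s)^{1/2}u(n/2)\le C_K'u(n).$$
This proves (17).

If $\mathbb E\tau<\infty$, then in both cases $\sum_n\mathbb P(|X_n|\le K)<\infty$ for all $K$. The Borel–Cantelli lemma proves part 2.

Whatever the value of $\mathbb E\tau$, we have $u(n)\to0$, so $\mathbb P(|X_n|\le K)\to0$ for every $x$ and $K$. Thus the prepared recursion has no stationary law.

### 6.4 Recurrence

Suppose $\mathbb E\tau=\infty$, so that we are in Case II. For a constant $K_0\ge1$, put
$$V_n=\big\{\|A_1\cdots A_k\|\le K_0e^{-k^{0.4}}\text{ and }|B_k|\le K_0e^{k^{0.1}}\text{ for all }1\le k\le n\big\}.$$
We claim that, for $K_0$ large,
$$\mathbb P(V_n)\ge c\,u(n).\tag{18}$$

For dyadic $s$, let $E'_s\in\mathcal G_s$ be the event that one of the following fails:
$$\max_{k\le s}\big|\log\|A_1\cdots A_k\|-M_k\big|\le s^{0.47},\qquad\max_{k\le s}\log^+|B_k|\le s^{0.05},\qquad\sup_{t\le s}|\beta_t|\le s^{0.51}.$$
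By (9), $\mathbb P(E'_s)$ decays faster than every power.

Under $\mathbb P'=Z\,\mathbb P$, the process $\beta'=\beta+fv$ is a Brownian motion. The density $Z$ is the product of a $\mathcal G_s$-measurable factor and a $\mathcal G^s$-measurable factor, so these σ-fields remain independent. Also $\mathbb P'(E'_s)\le C\,\mathbb P(E'_s)^{1/2}$.

Let $\mathcal K=\{\sup_{t\le n}M_t(\beta')\le1\}$, so that $\mathbb P'(\mathcal K)=u(n)$. Lemma 11(b), applied to $\beta'$, gives $\mathbb P'(E'_s\cap\mathcal K)\le Cs^{-1}u(n)$. So there is a dyadic $s_0$, independent of $n$, such that
$$\mathcal E=\mathcal K\setminus\bigcup_{s\ge s_0}E'_s\quad\text{satisfies}\quad\mathbb P'(\mathcal E)\ge u(n)/2 .$$
On $\mathcal E$, the variable $\Xi$ is bounded by a constant, and hence so is $Z$, by (13). Therefore $\mathbb P(\mathcal E)\ge cu(n)$.

On $\mathcal E$, inequality (12) gives $M_k\le1-f(k)$ for $k\le n$. Thus
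$$\log\|A_1\cdots A_k\|\le1-f(k)+(s_0+2k)^{0.47}\le C-k^{0.4}.$$
Similarly $\log^+|B_k|\le C+k^{0.1}$. So $\mathcal E\subset V_n$ for large $K_0$, which proves (18).

Let $V_n^*$ be the event that the reversed sequence $(g_n,\dots,g_1)$ satisfies the conditions defining $V_n$. For $m<n$, the event $V_n^*$ implies that $(g_n,\dots,g_{m+1})$ satisfies those defining $V_{n-m}$. By independence,
$$\mathbb P(V_m^*\cap V_n^*)\le\mathbb P(V_m)\,\mathbb P(V_{n-m}).$$
By (18), $\sum_n\mathbb P(V_n)=\infty$. The Kochen–Stone lemma [14] gives
$$\mathbb P(V_n^*\text{ infinitely often})\ge\limsup_{k\to\infty}\frac{\big(\sum_{n\le k}\mathbb P(V_n^*)\big)^2}{\sum_{m,n\le k}\mathbb P(V_m^*\cap V_n^*)}\ge\frac12 .$$

Let $X^x$ be the recursion started at $x$. On $V_n^*$ we have $\|A_n\cdots A_1\|\le K_0e^{-n^{0.4}}$ and
$$|X_n^0|\le K:=K_0^2\sum_{k\ge1}e^{k^{0.1}-(k-1)^{0.4}}.$$
So with probability at least $1/2$ there is a subsequence along which $A_n\cdots A_1\to0$ and $\limsup|X_n^0|\le K$.

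Since the $A_i$ are invertible, this event is unaffected by changing finitely many $g_i$. By Kolmogorov's zero–one law it has probability 1. Finally, $X_n^x=X_n^0+A_n\cdots A_1x$, which proves part 1. ∎

## 7. Diffusions and explicit criteria

**Proof of Theorem 2.** Observe (1) at the successive entrances of $\Lambda$ to state 1. This gives a recursion (2), whose exponent has the same sign as that of the flow.

The cycle length $\zeta$ has an exponential tail, and $\ell(A_1)\le C\zeta$. Given $\Lambda$, the vector $B_1$ is a nondegenerate Gaussian whose mean and covariance are bounded by $Ce^{C\zeta}$. So the moment assumptions hold, and no proper affine subspace is invariant.

The support of $\mu$ contains every $e^{tD_i}$ with $t\ge0$: take a cycle through $i$ and let all other holding times tend to zero. It is also contained in the closure of the path-connected group generated by these matrices. Hence $\iota=1$, and $\mathcal A$ is the unital algebra generated by the $D_i$. To prepare the recursion it suffices to insert identity steps, which does not change its stationary laws.

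On an isometric type, $e^{tD_i}$ is bounded for $t\in\mathbb R$. So an isometric type forces every $D_i$ to have an eigenvalue on the imaginary axis.

The recursion is now classified as follows.

- If $\lambda<0$, it has an ergodic stationary solution that attracts all trajectories [8, 9]. So it returns infinitely often to a fixed ball.
- If $\lambda>0$, take $j$ with $\lambda_j>0$. The proof of (15) uses only the absence of invariant affine subspaces. Proposition 9(a) for the word $(j)$, with (7), gives $\log|X_n|\ge cn$ w.o.p. for the prepared recursion. So it is transient.
- If $\lambda=0$ and no type is isometric, Theorem 1 applies. There is no stationary law, by Section 6.3.

It remains to pass to continuous time. Starting in regime 1 from a fixed ball, the probability of lying in a given nonempty open set at time 1 is bounded below, by the conditional Gaussian law. Starting from a fixed ball in any regime, the position at the next entrance to state 1 lies in a fixed larger ball with probability at least $1/2$. By Lévy's zero–one law, these two facts transfer recurrence and transience, respectively.

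A stationary law of the recursion gives one for the diffusion by averaging over a cycle. Conversely, a stationary diffusion gives one for the recursion, namely the Palm law at entrance times. ∎

**Proof of Theorem 3.** (1) Here $M$ is a nondegenerate real Brownian motion, so $\mathbb E\tau=\infty$.

(2) If neither word is admissible, then $M=\max(W^1,W^2)$. Put
$$H=(1-W^1)(1-W^2),\qquad\gamma=\Sigma_{12}.$$
If $(1,2)$ is admissible, then $M_t=W_t^2+\max_{s\le t}(W^1_s-W^2_s)$. Put
$$H=(1-M)(1+M-2W^1),\qquad\gamma=2\Sigma_{12}-\Sigma_{22}.$$
In the second case, the running maximum increases only when $M=W^1$, and there $\partial H/\partial M=2(W^1-M)=0$.

In both cases Itô's formula shows that $H_t-\gamma t$ is a martingale. Moreover $H\ge0$ on $[0,\tau]$, $H_0=1$ and $H_\tau=0$. Hence
$$0\le\mathbb EH_{t\wedge\tau}=1+\gamma\,\mathbb E(t\wedge\tau).$$
If $\gamma<0$, this gives $\mathbb E\tau<\infty$.

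Conversely, suppose $\mathbb E\tau<\infty$. By Doob's inequality, $\sup_{t\le\tau}|W_t|^2$ is integrable. Since $|H_t|\le C(1+\sup_{s\le t}|W_s|^2)$, dominated convergence gives $0=1+\gamma\,\mathbb E\tau$. So $\gamma<0$.

(3) If $J=0$, admissible words are constant and $M=\max_jW^j$. If the spherical domain is empty, we are in Case I and $\mathbb E\tau<\infty$.

Otherwise, $\tau$ is the exit time of a standard Brownian motion in $\mathbb R^m$ from $\{y:\langle w_j,y\rangle\le1\ \forall j\}$. This polyhedron lies between two translates of the cone over the spherical domain, each containing the origin in its interior. The probability of staying in such a cone up to time $T$ is asymptotic to $cT^{-p/2}$, where $p>0$ and $p(p+m-2)$ is the first Dirichlet eigenvalue [4]. So $\mathbb E\tau=\infty$ exactly when $p\le2$, that is, when the eigenvalue is at most $2m$. ∎

**Proof of Corollary 4.** With one critical type, Theorem 3(1) applies. In dimension two, there are two critical types exactly when the $D_i$ have the displayed form.

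In that case $\Sigma$ is a positive multiple of the asymptotic covariance of $\int_0^t(a_1,a_2)(\Lambda_s)\,ds$, which is $\Gamma$. The algebra $\mathcal A$ is upper triangular and contains $I$ and a matrix with distinct eigenvalues. If it is commutative, it is diagonal in some basis. Otherwise it is the whole upper triangular algebra, so $(1,2)$ is admissible and $(2,1)$ is not. Theorems 2 and 3(2) complete the proof. ∎
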